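# The fourth cumulant controls smoothness: sharp superconvergence for Gaussian and non-Gaussian chaos

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a polynomial of degree $q$ in a Gaussian field, whose component in the $q$th Wiener chaos has variance $1$ and fourth cumulant $\kappa$. We prove that
$$|\mathbb E e^{itF}|\le (1+\kappa t^2)^{-6^{-q}/\kappa}\qquad\text{for all }t\in\mathbb R,$$
with no further assumption. The same bound holds for the Laplace transform of the squared norm of the Malliavin derivative. Thus $F$ has at least of order $1/\kappa$ negative Malliavin moments and density derivatives, and this order is optimal. We deduce an explicit, unconditional form of the Hu–Lu–Nualart density estimate, valid also when the order of the chaos grows. This answers two questions of Herry, Malicet and Poly. The inequality extends to homogeneous sums of any degree in independent variables whose characteristic functions decay like a power. The proof passes to complex Gaussian variables and uses Hörmander's $L^2$ estimate.

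## 1. Introduction

We use the standard notation of Gaussian analysis [17]. For an isonormal process over a real separable Hilbert space $\mathfrak H$, let $\mathcal H_q$ be the $q$th Wiener chaos, $I_q$ the multiple integral, $D$ the Malliavin derivative and $L$ the Ornstein–Uhlenbeck generator.

A *normalized polynomial of degree $q\ge2$* is a random variable
$$F=I_q(f)+\sum_{j=0}^{q-1}I_j(f_j),\qquad \mathbb E\,I_q(f)^2=q!\|f\|^2=1 .$$
The lower-order terms are arbitrary, and no bound on them is assumed. Put
$$\kappa=\kappa(f)=\mathbb E\,I_q(f)^4-3>0,\qquad w_F=\|DF\|^2/q .$$

### Previous results

On a fixed chaos, convergence to the normal law is equivalent to $\kappa\to0$ (Nualart and Peccati [19]). Hu, Lu and Nualart [12] bounded the uniform distance between the densities, and between their derivatives, by $C\sqrt\kappa$. They had to assume negative moments of $w_F$. They identified the verification of this assumption as the main difficulty, and carried it out in the second chaos. Breuer–Major sums were treated in [13] under spectral conditions.

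Herry, Malicet and Poly [9] then proved *superconvergence*. For each $q$ and $k$ there are constants $\alpha_{q,k}>0$ and $C_{q,k}$ such that, if $F\in\mathcal H_q$ and $\kappa<\alpha_{q,k}$, the density of $F$ is within $C_{q,k}\sqrt\kappa$ of the normal density in $C^k$. They also treat vectors, and lower-order terms bounded in $L^2$. In [9, §1.3.1] they pose two problems:

1. Find $\alpha_{q,k}$ and $C_{q,k}$ explicitly.
2. Treat orders $q_n\to\infty$, possibly at a prescribed speed.

For fixed $q$ and sufficiently far along a convergent sequence, the optimal rate is the larger of the absolute third and fourth cumulants. This is due to Ebina, Nourdin and Peccati [7], and for vectors to Chen, Chen and Liu [4]. These results do not say when smoothness begins.

For general polynomials, the optimal universal small-ball and Fourier exponent is $1/q$ [3, 16], which does not give a bounded density. For non-Gaussian inputs, convergence in total variation is known in every degree [1]. To my knowledge, superconvergence for nonlinear homogeneous sums of general inputs was known only for quadratic forms, with inputs that are smooth Gaussian functionals [10].

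### New results

Throughout, $c_q=6^{-q}$.

**Theorem 1.** *For every normalized polynomial $F$ of degree $q$ and every $t\in\mathbb R$,*
$$\max\Big\{|\mathbb Ee^{itF}|,\ \mathbb Ee^{-t^2w_F}\Big\}\le(1+\kappa t^2)^{-c_q/\kappa}. \tag{1}$$
*In particular, $\|1/w_F\|_{L^p}\le2\cdot6^q$ for every integer $1\le p\le c_q/(2\kappa)$.*

The bound is Gaussian for $|t|\le\kappa^{-1/2}$, and beyond that range it is a power with exponent of order $1/\kappa$. So $F$ is as smooth as a sum of about $1/\kappa$ independent variables, although it need have no such structure. Section 7 shows that (1) is optimal at all frequencies simultaneously, apart from the value of $c_q$.

**Theorem 2.** *Let $\mathbf F=(F_1,\dots,F_m)$ have components in $\mathcal H_q$, $q\ge2$, and identity covariance. Let $\kappa$ be the largest fourth cumulant of $\theta\cdot\mathbf F$ over unit vectors $\theta$. If $k\ge0$ is an integer and*
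$$\kappa\le\frac{6^{-q}}{2(k+m+2)},$$
*then $\mathbf F$ has a density $p\in C^k(\mathbb R^m)$. With $\phi_m$ the standard normal density,*
$$\|\partial^\alpha p-\partial^\alpha\phi_m\|_\infty\le4\,(2k+2m)^{k/2}\,6^{q(k+m)/2}\sqrt\kappa\qquad(|\alpha|=k).$$

This solves the first problem. Together with Section 7, it shows that the best threshold for a $C^k$ density, $k\ge1$, satisfies
$$\frac{6^{-q}}{2k+6}\le\alpha_{q,k}\le\frac{33}{k}.$$
It also gives an immediate answer to the second problem, in its prescribed-speed form.

**Corollary 3.** *Let $F_n\in\mathcal H_{q_n}$, $q_n\ge2$, have variance $1$ and fourth cumulants $\kappa_n\to0$. If $6^{q_n}\kappa_n\to0$, the densities converge uniformly to the normal density. If $q_n=o(\log(1/\kappa_n))$, so do their derivatives of every order.*

The next result covers the multivariate setting of [12], in which the orders may differ.

**Corollary 4.** *Let $F_i\in\mathcal H_{q_i}$, $i\le m$, have identity covariance and Malliavin matrix $\gamma$, where $1\le q_i\le q$ and $q\ge2$. Let $\kappa$ be the largest fourth cumulant of a unit linear combination of components of equal order. If $p\ge1$ is an integer and $\kappa\le(4\cdot18^qmp)^{-1}$, then $\mathbb E(\det\gamma)^{-p}\le C(q,m,p)$.*

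The inputs need not be Gaussian.

**Theorem 5.** *Let $q\ge2$ and $0<\theta\le1/4$. Let $\xi_1,\dots,\xi_n$ be independent, with $|\mathbb Ee^{iu\xi_j}|\le(1+u^2)^{-\theta}$ for all $u$ and $j$. Let $f$ be symmetric, vanish on diagonals, and satisfy $q!\|f\|^2=1$. Put*
$$Q=\sum_{i_1,\dots,i_q}f(i_1,\dots,i_q)\,\xi_{i_1}\cdots\xi_{i_q}+P(\xi),$$
*where $P$ is any real polynomial of degree less than $q$. Then, with $\kappa=\kappa(f)$ and a constant $c=c(q,\theta)>0$,*
$$|\mathbb Ee^{itQ}|\le(1+\kappa t^2)^{-c/\kappa}\qquad(t\in\mathbb R).$$

**Corollary 6.** *Let the $\xi_i$ be i.i.d. and centered, with variance $1$, finite third absolute moment, and $|\mathbb Ee^{iu\xi_1}|=O(|u|^{-\varepsilon})$ for some $\varepsilon>0$. Let $Q_n$ be as in Theorem 5, with $q$ fixed, $P=0$ and $\kappa(f_n)\to0$. Then the densities of $Q_n$ converge uniformly to the normal density, together with their derivatives of every order.*

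When the maximal influence tends to zero, the invariance principle [18] shows that $\kappa(f_n)\to0$ is equivalent to convergence in law to the normal. So for these inputs, every such central limit theorem holds in $C^\infty$.

Finally, closeness to a normal law is not essential. Let $\Sigma_R$ be the set of sums of $R$ symmetrized products $g\tilde\otimes h$, where $g\in\mathfrak H^{\otimes r}$, $h\in\mathfrak H^{\otimes(q-r)}$, and $r\in\{1,\dots,q-1\}$ may vary from term to term.

**Theorem 7.** *Let $F$ be a normalized polynomial of degree $q$, let $R\ge1$ be an integer, and put $\eta=\operatorname{dist}(f,\Sigma_R)/\|f\|$. There is $c=c(q)>0$ such that*
$$\max\Big\{|\mathbb Ee^{itF}|,\ \mathbb Ee^{-t^2w_F}\Big\}\le(1+t^2/R)^{-c\eta^8R}.$$

Hence, if $\mathbb Ew_F^{-p}=\infty$ for some $p\ge1$, the top kernel is within any relative distance $\delta\in(0,1)$ of a sum of $O_q(p\delta^{-8})$ products. Kane's decomposition lemma [15] gives a much finer approximation, but bounds the number of products only by an iterated exponential. Here that number is linear in $p$.

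**Method.** Section 2 uses Weyl differencing, known in probability as the symmetrization inequality [8], to pass to a holomorphic multilinear map. Section 3 bounds the Laplace transform of its squared norm through the logarithmic derivative, as in Janson's inequality [14]. The tilted measures that appear need not be log-concave, but over $\mathbb C$ their potentials are plurisubharmonic. Hörmander's estimate then supplies a variance inequality. This use of rotation invariance comes from Berndtsson [2] and Cordero-Erausquin [5]. Writing $\mathbb Ee^{-t^2w_F}$ as a characteristic function is a device used in [9, 10].

We use two elementary facts, valid for $x\ge0$. The function $\kappa\mapsto(1+\kappa x)^{-1/\kappa}$ is nondecreasing, and
$$1+bx\ge(1+x)^b\qquad(0\le b\le1). \tag{2}$$

## 2. From real polynomials to complex multilinear maps

Let $q\ge2$, $d=q-1$ and $[q]=\{1,\dots,q\}$. We identify a real tensor $T\in(\mathbb R^n)^{\otimes q}$ with a $q$-linear form, and write $\|T\|$ for its Euclidean norm.

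For $\varnothing\ne I\subsetneq[q]$, let $T_I$ be the matrix whose rows are indexed by the indices in positions $I$ and whose columns are indexed by the others. Put
$$\|T\|_I^4=\operatorname{tr}\big[(T_IT_I^{\mathsf T})^2\big],\qquad K(T)=\sum_{\varnothing\ne I\subseteq[d]}|I|\,\|T\|_I^4 .$$
Thus $\|T\|_I$ is the Schatten $4$-norm of $T_I$. For symmetric $f$ and $|I|=r$ we have $\|f\|_I^4=\|f\otimes_rf\|^2$.

Define the complex multilinear map
$$V_T:(\mathbb C^n)^d\to\mathbb C^n,\qquad V_T(z_1,\dots,z_d)=T(z_1,\dots,z_d,\cdot).$$
Let $Z$ be a standard complex Gaussian vector in $(\mathbb C^n)^d$, with density proportional to $e^{-|z|^2}$. Then $\mathbb E|V_T(Z)|^2=\|T\|^2$. Set
$$\Lambda_T(s)=\mathbb E\exp\big(-s|V_T(Z)|^2\big).$$

We need the usual iterated Cauchy–Schwarz inequality. Let $X_1,\dots,X_k,Y$ be independent, and let $X_j^0,X_j^1$ be independent copies of $X_j$. For $\omega\in\{0,1\}^k$ write $X^\omega=(X_1^{\omega_1},\dots,X_k^{\omega_k})$. If $h$ is bounded and $\mathcal C$ denotes complex conjugation, then
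$$|\mathbb Eh(X_1,\dots,X_k,Y)|^{2^k}\le\mathbb E\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}h(X^\omega,Y). \tag{3}$$
For $k=1$ this says $|\mathbb Eh|^2\le\mathbb E|\mathbb E[h\mid Y]|^2$. The general case follows by applying this to each $X_j$ in turn.

**Proposition 8.** *Let $\Phi(x_1,\dots,x_q)$ be a real polynomial of total degree at most $q$ in $q$ blocks $x_j\in\mathbb R^n$. Let $T$ be its multilinear part, that is, the sum of its monomials of degree one in every block. If $X_1,\dots,X_q$ are independent standard real Gaussian vectors, then*
$$|\mathbb Ee^{i\Phi(X_1,\dots,X_q)}|\le\Lambda_T(2^{d-1})^{4^{-d}}.$$

*Proof.* Apply (3) with $h=e^{i\Phi}$, $k=d$ and $Y=X_q$. The alternating sum $\sum_\omega(-1)^{|\omega|}\Phi(X^\omega,X_q)$ kills every monomial that omits one of the first $d$ blocks. A surviving monomial that involves $x_q$ must be multilinear, since its degree is at most $q$. So the alternating sum equals
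$$T(X_1^0-X_1^1,\dots,X_d^0-X_d^1,X_q)$$
plus a real quantity that does not involve $X_q$.

Integrate in $X_q$ and take absolute values. Since $X_j^0-X_j^1$ has the law of $\sqrt2X_j$, we get
$$|\mathbb Ee^{i\Phi}|^{2^d}\le\mathbb E\exp\big(-2^{d-1}|V_T(X_1,\dots,X_d)|^2\big). \tag{4}$$

Now put $Z_j=(X_j^0+iX_j^1)/\sqrt2$. By multilinearity and Cauchy–Schwarz,
$$|V_T(Z)|^2=2^{-d}\Big|\sum_\omega i^{|\omega|}V_T(X^\omega)\Big|^2\le\sum_\omega|V_T(X^\omega)|^2 .$$
Apply (3) again, with $h=\exp(-2^{d-1}|V_T|^2)$. It shows that the $2^d$th power of the right side of (4) is at most $\Lambda_T(2^{d-1})$. ∎

## 3. The complex estimate

We use Hörmander's theorem in the following form ([11]; [6, Ch. VIII, Theorem 6.1]).

> Let $\varphi$ be smooth and strictly plurisubharmonic on $\mathbb C^N$, with Levi form $\mathcal L_z(v)=\sum_{j,k}\partial_j\bar\partial_k\varphi(z)\,v_j\bar v_k$. Let $g$ be smooth and real. Suppose that $|\sum_j\partial_jg(z)v_j|^2\le h(z)\mathcal L_z(v)$ for all $z,v$, where $\int he^{-\varphi}<\infty$. Then there is $u$ with $\bar\partial u=\bar\partial g$ and $\int|u|^2e^{-\varphi}\le\int he^{-\varphi}$.

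**Lemma 9.** *In this situation, suppose that $\mu\propto e^{-\varphi}dz$ is a probability measure and $g\in L^2(\mu)$. If $\varphi$ and $g$ are invariant under all rotations $z\mapsto e^{i\vartheta}z$, then $\operatorname{Var}_\mu g\le\int h\,d\mu$.*

*Proof.* The function $H=g-u$ is entire and lies in $L^2(\mu)$. Put $g_0=g-\int g\,d\mu$. Averaging over rotations gives $\int g_0H\,d\mu=H(0)\int g_0\,d\mu=0$. Hence $\int g_0^2\,d\mu=\int g_0u\,d\mu$, and Cauchy–Schwarz finishes the proof. ∎

Fix a tensor $T$ with $\|T\|=1$ and write $V=V_T$. For $s\ge0$, let $\mathbb E_s$ and $\operatorname{Var}_s$ refer to the probability measure on $(\mathbb C^n)^d$ proportional to
$$\exp\big(-|z|^2-s|V(z)|^2\big)\,dz .$$

Write $V(z)=M_jz_j$, where the matrix $M_j$ depends only on the blocks other than $z_j$. Conditionally on those blocks, $z_j$ is a centered circular complex Gaussian vector with covariance
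$$(\mathrm{Id}+sM_j^*M_j)^{-1}\le\mathrm{Id}. \tag{5}$$

**Lemma 10.** *If $H$ has polynomial growth and is convex in each block separately, then $\mathbb E_sH\le\mathbb E_0H$.*

*Proof.* By (5), conditionally on the other blocks, we can make $z_1$ standard by adding an independent centered Gaussian vector. Jensen's inequality gives $\mathbb E_sH\le\mathbb E_sH_1$, where $H_1$ is the standard Gaussian average of $H$ in the first block. The function $H_1$ is again convex in each block, and does not depend on $z_1$. Repeat for blocks $2,\dots,d$. The final function is the constant $\mathbb E_0H$. ∎

**Lemma 11.** *For every $s>0$ and every real tensor $S$ of order $q$,*
$$\operatorname{Var}_s|V|^2\le s^{-1}\,\mathbb E_s|V|^2,\qquad\operatorname{Var}_s|V_S|^2\le K(S). \tag{6}$$

*Proof.* The weight $\varphi=|z|^2+s|V|^2$ and the functions $|V|^2$, $|V_S|^2$ are rotation invariant. Since $V$ is holomorphic,
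$$\mathcal L_z(v)=|v|^2+s|V'(z)v|^2 .$$
The holomorphic derivative of $|V|^2$ in the direction $v$ is $\langle V'(z)v,V(z)\rangle$. So Lemma 9 applies with $h=|V|^2/s$, which proves the first inequality.

For the second, write $V_S(z)=N_jz_j$ as above. Since $\mathcal L_z(v)\ge|v|^2$, Lemma 9 applies to $|V_S|^2$ with $h=\sum_j|N_j^*N_jz_j|^2$. Therefore
$$\operatorname{Var}_s|V_S|^2\le\sum_{j=1}^d\mathbb E_s|N_j^*N_jz_j|^2\le\sum_{j=1}^d\mathbb E_s\operatorname{tr}\big[(N_j^*N_j)^2\big]\le\sum_{j=1}^d\mathbb E_0\operatorname{tr}\big[(N_j^*N_j)^2\big].$$
The middle step uses (5). The last uses Lemma 10, which applies because the trace is the fourth power of a norm of $N_j$, and $N_j$ is linear in each block on which it depends.

It remains to compute the last expectation. With $N=N_j$,
$$\operatorname{tr}\big[(N^*N)^2\big]=\sum_{a,a',b,b'}\overline{N_{ba}}\,N_{ba'}\,\overline{N_{b'a'}}\,N_{b'a}.$$
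Here $a,a'$ are indices in position $j$, and $b,b'$ are indices in position $q$. For each other block, with coordinates $\zeta_i$, the complex Wick formula reads
$$\mathbb E_0\big[\bar\zeta_{i_1}\zeta_{i_2}\bar\zeta_{i_3}\zeta_{i_4}\big]=\delta_{i_1i_2}\delta_{i_3i_4}+\delta_{i_1i_4}\delta_{i_2i_3}.$$
The first term contracts this block in the same pattern as position $q$, and the second in the same pattern as position $j$. A choice of one term per block therefore contributes $\|S\|_I^4$, where $I$ consists of $j$ and the blocks contracted like it. Thus
$$\mathbb E_0\operatorname{tr}\big[(N_j^*N_j)^2\big]=\sum_{I\subseteq[d],\ I\ni j}\|S\|_I^4 .$$
Summing over $j$ gives $K(S)$. ∎

**Proposition 12.** *Let $\|T\|=1$ and $s\ge0$.*

*(a) If $K\ge K(T)$, then $\Lambda_T(s)\le(1+4Ks)^{-1/(4K)}$.*

*(b) Suppose $\|S\|=1$, $\langle T,S\rangle\ge\eta>0$ and $K\ge K(S)$. Put $s_0=\eta^4/(64K)$. Then $\Lambda_T(s)\le(1+s/s_0)^{-\eta^2s_0/4}$.*

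*Proof.* Let $a(s)=\mathbb E_s|V|^2=-(\log\Lambda_T)'(s)$. Then $a(0)=1$ and $a'(s)=-\operatorname{Var}_s|V|^2$. By the first inequality in (6),
$$s\mapsto s\,a(s)\quad\text{is nondecreasing}. \tag{7}$$

(a) The second inequality in (6) gives $a(s)\ge1-Ks$. For $s\le1/(2K)$ this is at least $1/(1+4Ks)$. For $s\ge1/(2K)$, (7) gives $a(s)\ge1/(4Ks)$. Thus $a(s)\ge1/(1+4Ks)$ for all $s$, and we integrate.

(b) Since $a\le1$, (6) gives
$$\Big|\frac{d}{ds}\mathbb E_s|V_S|^2\Big|=\big|\operatorname{Cov}_s(|V_S|^2,|V|^2)\big|\le\sqrt{K/s}.$$
Fix $s\le s_0$. By Lemma 10, the symmetric bilinear form
$$\beta(U,U')=\langle U,U'\rangle-\mathbb E_s\operatorname{Re}\langle V_U,V_{U'}\rangle$$
on real tensors is positive semidefinite. We have $\beta(T,T)\le1$ and $\beta(S,S)\le2\sqrt{Ks}\le\eta^2/4$. Hence $\beta(T,S)\le\eta/2$. Since $\mathbb E_s|V_S|^2\le1$, it follows that
$$\eta/2\le\mathbb E_s\operatorname{Re}\langle V,V_S\rangle\le\sqrt{a(s)}.$$
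With (7), this gives $a(s)\ge(\eta^2/4)/(1+s/s_0)$ for all $s\ge0$. Integrate. ∎

## 4. Proofs of Theorems 1 and 7

We may assume $\mathfrak H=\mathbb R^n$. Indeed, project all kernels onto the span of the first $n$ vectors of an orthonormal basis and renormalize. As $n\to\infty$, the polynomials and their derivatives converge in $L^2$, and $\kappa$ and $\operatorname{dist}(f,\Sigma_R)$ converge. So let $F$ be a polynomial on $\mathbb R^n$ with leading part $f(x,\dots,x)$, and put $\hat f=f/\|f\|=\sqrt{q!}\,f$.

Consider the phases
$$\Phi_1=tF\Big(\frac{x_1+\dots+x_q}{\sqrt q}\Big),\qquad\Phi_2=t\sqrt{\frac2q}\;x_q\cdot\nabla F\Big(\frac{x_1+\dots+x_d}{\sqrt d}\Big).$$
They satisfy $\mathbb Ee^{i\Phi_1}=\mathbb Ee^{itF}$ and $\mathbb Ee^{i\Phi_2}=\mathbb Ee^{-t^2w_F}$. Their multilinear parts are
$$t\,q!\,q^{-q/2}f\qquad\text{and}\qquad t\sqrt{2/q}\;q!\,d^{-d/2}f .$$
Both are multiples of $\hat f$ with squared norm at least $t^2q!/q^q$. Proposition 8 gives
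$$\max\Big\{|\mathbb Ee^{itF}|,\ \mathbb Ee^{-t^2w_F}\Big\}\le\Lambda_{\hat f}(\lambda_qt^2)^{4^{1-q}},\qquad\lambda_q=2^{q-2}q!/q^q. \tag{8}$$

**Proof of Theorem 1.** The fourth moment identity of [19] is
$$\kappa=\sum_{r=1}^{q-1}\binom qr^2\Big[\|\hat f\otimes_r\hat f\|^2+\binom{2q-2r}{q-r}\|\hat f\,\tilde\otimes_r\hat f\|^2\Big]. \tag{9}$$
Since $r(q-r)\le\binom qr$, we have
$$r\binom{q-1}r=\frac{r(q-r)}q\binom qr\le\frac1q\binom qr^2 .$$
Hence $K(\hat f)\le\kappa/q$. By Proposition 12(a), the right side of (8) is at most
$$(1+b\kappa t^2)^{-q4^{-q}/\kappa},\qquad b=2^qq!/q^{q+1}.$$
Here $b=1$ for $q=2$. For $q\ge3$, the bound $q!\le((q+1)/2)^q$ gives $b\le e/q<1$. Now (1) follows from (2), because
$$bq4^{-q}=q!/(2q)^q\ge(2e)^{-q}\ge6^{-q}.$$

Finally, if $p\le c_q/(2\kappa)$ is a positive integer, then
$$\mathbb Ew_F^{-p}\le\frac1{\Gamma(p)}\int_0^\infty s^{p-1}(1+\kappa s)^{-c_q/\kappa}ds=\prod_{j=1}^p\frac1{c_q-j\kappa}\le(2/c_q)^p.\qquad∎$$

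**Proof of Theorem 7.** Assume $\eta>0$. Call a unit tensor $A$ an *atom* if some matrix $A_I$ has rank one.

Put $g_0=\hat f$. Given $g_k$, choose an atom $A_{k+1}$ that maximizes $\sigma_k=\langle g_k,A_{k+1}\rangle$. Thus $\sigma_k$ is the largest operator norm of the matrices $(g_k)_I$. Let $g_{k+1}$ be the projection of $\hat f$ onto the orthogonal complement of $A_1,\dots,A_{k+1}$. Then $\|g_{k+1}\|^2\le\|g_k\|^2-\sigma_k^2$, so $\sigma_k^2\le1/R$ for some $k<R$.

The symmetrization of $\hat f-g_k$ lies in $\Sigma_R$, and symmetrization does not increase norms. Hence $\|g_k\|\ge\eta$. The unit tensor $S=g_k/\|g_k\|$ satisfies
$$\langle\hat f,S\rangle=\|g_k\|\ge\eta,\qquad\|S\|_I^4\le\|S_I\|_{\rm op}^2\le\frac1{R\eta^2}.$$
Apply Proposition 12(b) with $K=q2^q/(R\eta^2)$, so that $s_0=\eta^6R/(64q2^q)\le R$. This gives
$$\Lambda_{\hat f}(s)\le(1+s/R)^{-\eta^8R/(256q2^q)}.$$
The theorem follows from (8) and (2). ∎

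## 5. Densities

We first combine Theorem 1 with a second-order Stein estimate whose constants do not depend on $q$.

**Lemma 13.** *If $F\in\mathcal H_q$ has variance $1$ and characteristic function $\psi$, then*
$$|\psi(t)-e^{-t^2/2}|\le6\sqrt\kappa\,(1+\kappa t^2)^{-c_q/(2\kappa)}. \tag{10}$$

*Proof.* It suffices to take $t>0$. Put $W=w_F-1$ and $\sigma^2=\mathbb EW^2$. It is standard that $\sigma^2\le\kappa/3$ [17, (5.2.7)]. With $A=-L/q$, the chain rule gives
$$Ae^{itF}=(itF+t^2+t^2W)e^{itF}. \tag{11}$$

Let $\Pi$ be the orthogonal projection onto the chaoses of order at most $2q$. Then $\Pi W=W$, and $0\le A\le2$ on the range of $\Pi$. By (11), the function $u(t)=\Pi e^{itF}$ solves
$$u'=(A/t-t)u-t\,\Pi(We^{itF}).$$
The propagator of this equation from time $s$ to time $t$ is $(t/s)^Ae^{-(t^2-s^2)/2}$. For $t\ge s\ge2$ its norm is at most $e^{-(t^2-s^2)/4}$, because $t^2/s^2\le1+(t^2-s^2)/4$. Variation of constants from time $2$ gives
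$$\|u(t)\|_2\le e^{1-t^2/4}+2\sigma .$$
This also holds for $t\le2$, since $\|u(t)\|_2\le1$.

Taking expectations in (11) gives $\psi'+t\psi=-t\,\mathbb E[Wu(t)]$. Therefore
$$|\psi(t)-e^{-t^2/2}|\le\sigma\int_0^tse^{-(t^2-s^2)/2}\big(e^{1-s^2/4}+2\sigma\big)ds\le2e\sigma e^{-t^2/4}+2\sigma^2\le4\sqrt\kappa\,e^{-t^2/4}+\kappa .$$

Let $B$ be the right side of (1). We have $B\ge e^{-t^2/2}$, so the same difference is also at most $2B$. Combining the two bounds, it is at most
$$4\sqrt{\kappa B}+\min(\kappa,2B)\le(4+\sqrt2)\sqrt{\kappa B}.\qquad∎$$

**Proof of Theorem 2.** The right side of (10) increases with $\kappa$. Applying (10) in every direction gives
$$|\mathbb Ee^{it\cdot\mathbf F}-e^{-|t|^2/2}|\le6\sqrt\kappa\,(1+\kappa|t|^2)^{-N},\qquad N=\frac{c_q}{2\kappa}.$$
Put $\nu=(k+m)/2$. The hypothesis says that $N\ge2\nu+2$. In polar coordinates,
$$\frac1{(2\pi)^m}\int_{\mathbb R^m}\frac{|t|^k\,dt}{(1+\kappa|t|^2)^N}=(4\pi)^{-m/2}\,\frac{\Gamma(\nu)}{\Gamma(m/2)}\,\frac{\Gamma(N-\nu)}{\kappa^\nu\,\Gamma(N)}.$$
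Recall that $(\log\Gamma)'(x)\le\log x$ for $x>0$ and $(\log\Gamma)'(x)\ge\log(x-1)$ for $x>1$. So the first fraction on the right is at most $\nu^{k/2}$. The second is at most $(\kappa(N-\nu-1))^{-\nu}\le(4/c_q)^\nu$. The whole expression is therefore at most
$$\pi^{-m/2}(2k+2m)^{k/2}\,6^{q(k+m)/2}.$$
Fourier inversion proves the theorem, since $6/\sqrt\pi<4$. ∎

The same integral, applied to (1), bounds the density of any normalized polynomial. For example, if $\kappa\le6^{-q-1}$, then
$$\sup_x\mathbb P(|F-x|\le\varepsilon)\le2\cdot6^{q/2}\varepsilon,$$
whatever the lower-order terms. The general Carbery–Wright bound has order $\varepsilon^{1/q}$.

**Proof of Corollary 4.** Constants $C$ depend only on $q,m,p$. Put $a=3^q$ and $P=2amp$, so that $2\kappa P\le c_q$. For $0<\varepsilon\le1/q$, let
$$E=\Big\{\sum_i\|DF_i\|^2\le\varepsilon^{-2}\Big\}.$$
By hypercontractivity, $\mathbb P(E^c)\le C\varepsilon^{9amp}$.

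Fix a unit vector $\theta$, and let $\theta^{(j)}$ be its part on the components of order $j$. Choose the largest $j$ with $|\theta^{(j)}|\ge\varepsilon^{3^j}$. One exists because some part has norm at least $q^{-1/2}$. Put $b=\varepsilon^{3^j}$.

On $E$, the components of order greater than $j$ contribute at most $qb^3/\varepsilon\le b^2$ to $\|D(\theta\cdot\mathbf F)\|$. Suppose that $E$ occurs and that $\|D(\theta\cdot\mathbf F)\|\le2\varepsilon^{2a}$. Then the normalized polynomial
$$G=|\theta^{(j)}|^{-1}\sum_{l\le j}\theta^{(l)}\cdot\mathbf F$$
satisfies $\|DG\|\le3b\le3\varepsilon^3$. This is impossible if $j=1$. If $j\ge2$, it has probability at most $C\varepsilon^{6P}$, by Theorem 1 and Markov's inequality.

Take a union bound over an $\varepsilon^{2a+1}$-net of the unit sphere with at most $C\varepsilon^{-3am}$ points. The least eigenvalue $\lambda$ of $\gamma$ then satisfies
$$\mathbb P(\lambda\le\varepsilon^{4a})\le\mathbb P(E^c)+C\varepsilon^{6P-3am}\le C\varepsilon^{9amp}.$$
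Hence $\mathbb E\lambda^{-mp}\le C$. Since $\det\gamma\ge\lambda^m$, the result follows. ∎

## 6. Non-Gaussian inputs

**Proof of Theorem 5.**

*Step 1: decoupling.* Assign each index independently and uniformly to one of $q$ sets $B_1,\dots,B_q$. A tuple of distinct indices lies in $B_1\times\dots\times B_q$ with probability $q^{-q}$. So we can fix a partition for which
$$T=q!\,f\,\mathbf 1_{B_1\times\dots\times B_q}\qquad\text{satisfies}\qquad\|T\|^2\ge q!/q^q .$$
Each $T_I$ is a compression of $q!f_I$. By (9), $\|T\|_I^4\le q!^4\|f\|_I^4\le q!^2\kappa$.

As a polynomial in the blocks $(\xi_i)_{i\in B_j}$, the variable $Q$ has multilinear part $T$. Let $Y_j$ be the difference of two independent copies of the $j$th block. Then (3) with $k=q$ gives
$$|\mathbb Ee^{itQ}|^{2^q}\le\mathbb Ee^{itT(Y_1,\dots,Y_q)}.$$

*Step 2: replacement of the inputs.* Condition on all blocks except the $j$th. The phase becomes $u\cdot Y_j$ for some vector $u$, and the conditional expectation is
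$$\prod_{i\in B_j}|\chi_i(u_i)|^2\le\Big[\prod_{i\in B_j}(1+u_i^2)^{-1/2}\Big]^{4\theta},$$
where $\chi_i$ is the characteristic function of $\xi_i$.

The bracket is the characteristic function of the vector $Y_j'=(G_iG_i')_{i\in B_j}$, where all $G_i,G_i'$ are independent standard normals. Since $4\theta\le1$, Jensen's inequality lets us replace $Y_j$ by $Y_j'$, at the cost of raising the full expectation to the power $4\theta$. This argument does not use the laws of the other blocks. Applying it to each block in turn gives
$$|\mathbb Ee^{itQ}|\le\big(\mathbb Ee^{itT(Y_1',\dots,Y_q')}\big)^{(2\theta)^q}. \tag{12}$$

*Step 3: a Gaussian form of order $2q$.* The variable $T(Y_1',\dots,Y_q')$ has the law of a multilinear form in $2q$ independent standard Gaussian vectors, with tensor
$$\widetilde T(i_1,i_1',\dots,i_q,i_q')=T(i_1,\dots,i_q)\prod_j\delta_{i_ji_j'}.$$
Clearly $\|\widetilde T\|=\|T\|$. Let $J$ be a nonempty proper subset of the $2q$ positions.

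If $J$ separates no pair $(i_j,i_j')$, then $\widetilde T_J$ is some $T_I$ with zero rows and columns added.

If $J$ separates the $j$th pair, then $\widetilde T_J$ is block diagonal according to the value $i$ of $i_j$. Its $i$th block has the same Euclidean norm as the slice $T^{(i)}$ of $T$ at $i_j=i$. Hence
$$\|\widetilde T\|_J^4\le\sum_i\|T^{(i)}\|^4\le\sum_{i,l}\langle T^{(i)},T^{(l)}\rangle^2=\|T\|_{\{j\}}^4 .$$

In both cases $\|\widetilde T\|_J^4\le q!^2\kappa$. It follows that $K(\widetilde T/\|T\|)\le C\kappa$ with $C=2q\,4^qq^{2q}$. Propositions 8 and 12(a), in order $2q$, give
$$\mathbb Ee^{itT(Y_1',\dots,Y_q')}\le\big(1+4^qC\|T\|^2\kappa t^2\big)^{-16^{-q}/(C\kappa)}.$$
Since $4^qC\|T\|^2\ge1$, this and (12) prove the theorem. ∎

**Proof of Corollary 6.** Let $\chi$ be the characteristic function of $\xi_1$. The ratio $-\log|\chi(u)|/\log(1+u^2)$ tends to $1/2$ at zero, and its lower limit at infinity is positive. It is bounded away from zero on compact sets not containing zero, because the law is not lattice. So the hypothesis of Theorem 5 holds for some $\theta$.

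By [19], the sums with kernels $f_n$ and Gaussian inputs converge in law to the normal. The universality theorem of [18] states that the same then holds for independent centered inputs of variance $1$ with bounded third absolute moments. Hence $\mathbb Ee^{itQ_n}\to e^{-t^2/2}$.

Given $k$, choose $\kappa_0>0$ with $2c/\kappa_0>k+1$. For large $n$, Theorem 5 bounds $|t|^k|\mathbb Ee^{itQ_n}|$ by the integrable function $|t|^k(1+\kappa_0t^2)^{-c/\kappa_0}$. Dominated convergence and Fourier inversion finish the proof. ∎

## 7. Optimality

**Proposition 14.** *For every $q\ge2$ and $n\ge1$ there is $F=I_q(f)$ of variance $1$, with $6/n\le\kappa\le33/n$, such that*
$$\mathbb Ee^{itF}\ge(1+\kappa t^2)^{-17/\kappa}\quad\text{for all }t,\qquad\mathbb Ew_F^{-n}=\infty,$$
*and the density of $F$ is not $C^n$.*

*Proof.* Choose $U\in\mathcal H_{q-2}$ with $\mathbb EU^2=1$ and $\mathbb EU^4\le4$. For $q=2$ take $U=1$. Otherwise take a normalized sum of sufficiently many independent products of $q-2$ independent standard normals. With independent copies $U_i$ and further independent standard normals $G_i,G_i'$, put
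$$F=n^{-1/2}\sum_{i=1}^nG_iG_i'U_i .$$
Then $\kappa=(9\,\mathbb EU^4-3)/n\in[6/n,33/n]$. By Jensen's inequality,
$$\psi(t):=\mathbb Ee^{itF}=\big[\mathbb E(1+t^2U^2/n)^{-1/2}\big]^n\ge(1+t^2/n)^{-n/2}.$$
This gives the first claim.

If all $2n$ variables $G_i,G_i'$ are at most $\varepsilon$ in absolute value, while the $U_i$ and $DU_i$ stay bounded, then $\|DF\|\le C\varepsilon$. This event has probability at least $c\varepsilon^{2n}$ for small $\varepsilon$, so $\mathbb Ew_F^{-n}=\infty$.

Finally, let $k$ be the even number among $n-1$ and $n$. If the density were $C^k$ near zero, then $\int t^k\psi(t)e^{-\varepsilon t^2}dt$ would stay bounded as $\varepsilon\downarrow0$. The lower bound on $\psi$ shows that it diverges. ∎

Thus the dependence on $\kappa$ and $t$ in Theorem 1 is optimal for every $q$, and so is the order $1/k$ of the threshold in Theorem 2. I do not claim that $6^{-q}$ is optimal. Whether (1) holds with a constant independent of $q$, which would remove the speed restriction in Corollary 3, remains open.
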